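\documentclass[a4paper,leqno,10pt]{article}

\usepackage[T1]{fontenc}
\usepackage{mathtools,amssymb,amsthm}
\usepackage{lmodern}
\usepackage[colorlinks]{hyperref}
\usepackage[textwidth=13cm,textheight=21cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmalph}{Theorem}
\renewcommand{\thethmalph}{\Alph{thmalph}}
\newtheorem{coralph}[thmalph]{Corollary}
\newtheorem*{claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\db}{\bar\partial}
\newcommand{\dvol}{d\mathrm{vol}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\DeclareMathOperator{\Id}{Id}

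\title{The lowest eigenvalue of the twisted Laplacian on compact surfaces and a Riemannian Torelli theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a closed orientable surface of genus at least two with an arbitrary smooth Riemannian metric, and let $\lambda_X(\chi)$ be the lowest eigenvalue of the Laplacian twisted by a unitary character $\chi$. We prove that the germ of $\lambda_X$ at the trivial character determines $X$ up to isometry. More precisely, any isomorphism between the first homology groups of two such surfaces which matches the two germs is, up to sign, induced by an isometry. No assumption is made on the curvature. The proof continues the Taylor coefficients of $\lambda_X$ to large non-unitary characters, where their poles reveal the Fourier transform of the area form on the Jacobian. Using induced representations, we also recover the metric of any compact orbisurface of negative Euler characteristic.
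\end{abstract}

\bigskip
{\noindent\small\textbf{Keywords} --- twisted Laplacian, non-unitary character, inverse spectral problem, Torelli theorem, twisted Selberg zeta function.}
\newline
{\noindent\small\textbf{Mathematics Subject Classification (2020)} --- Primary: 58J53; Secondary: 11M36, 14H40, 35R30.}

\section*{Introduction}

Let $X$ be a closed, connected, orientable surface of genus $g\geq 2$ with a smooth Riemannian metric. A character $\chi\colon H_1(X,\Z)\to\C^\times$ defines a twisted Laplacian $\Delta^\sharp_\chi$. This is the Laplacian of the universal cover acting on the functions $U$ such that
$$U(\gamma x)=\chi(\gamma)U(x)\qquad(\gamma\in\pi_1(X)).$$
If $\chi$ is unitary, then $\Delta_\chi^\sharp$ is self-adjoint, and we write $\lambda_X(\chi)$ for its lowest eigenvalue.

When $X$ is hyperbolic, the eigenvalues $s(1-s)$ of $\Delta_\chi^\sharp$ give the spectral zeros $s$ of the twisted Selberg zeta function $Z(s;\chi)$. B\'enard, Frahm and Spilioti \cite{BFS} established this for arbitrary irreducible twists on orbisurfaces. They deduced that the leading term at $s=0$ of the Ruelle zeta function $Z(s;\chi)/Z(s+1;\chi)$ is, up to sign, topological. We ask the opposite question: how much geometry does the dependence on the twist retain? We only use the zero which moves away from $s=1$. It satisfies $s(1-s)=\lambda_X(\chi)$, and the right-hand side makes sense for every metric.

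Our main theorem says that this one function retains all of the geometry.

\begin{thmalph}[Proposition~\ref{prop:conformal}, Theorems~\ref{thm:genus3} and~\ref{thm:genus2}]\label{thm:main}
Let $X_1$ and $X_2$ be closed, connected, orientable surfaces of genus at least two with smooth Riemannian metrics, and let $\Phi\colon H_1(X_1,\Z)\to H_1(X_2,\Z)$ be a group isomorphism. The following are equivalent:
\begin{enumerate}
\item\label{i1} $\lambda_{X_1}(\chi\circ\Phi)=\lambda_{X_2}(\chi)$ for all unitary characters $\chi$ in some neighborhood of the trivial character.
\item\label{i2} For every character $\chi$, the operators $\Delta^\sharp_{\chi\circ\Phi}$ on $X_1$ and $\Delta^\sharp_\chi$ on $X_2$ have the same spectrum.
\item\label{i3} There is an isometry $F\colon X_1\to X_2$ with $F_*=\pm\Phi$.
\end{enumerate}
\end{thmalph}

The metrics need not be negatively curved, analytic, generic or close to each other, and $\Phi$ is not assumed to preserve the intersection form. The sign in (\ref{i3}) cannot be avoided, because $\Delta^\sharp_{\chi^{-1}}$ is the transpose of $\Delta^\sharp_\chi$.

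The function $\lambda_X$ is analytic near the trivial character. Its Hessian is the Hodge norm divided by the area. Together with the intersection form, the Hessian determines the conformal structure by the theorem of Torelli. Theorem~\ref{thm:main} says that the whole Taylor series determines the whole metric.

There are two other ways to read the theorem. Characters of finite order are dense, so (\ref{i1}) is a statement on small eigenvalues of the finite cyclic covers of the two surfaces. Also, for a small real harmonic form $\theta$, the continuation of $-\lambda_X$ to the character $\exp\int\theta$ is the exponential growth rate of the expectation of $\exp\int\theta$ along Brownian paths. Hence the asymptotic cumulants of the homological winding of Brownian motion determine the surface.

The statement fails in higher dimension: the function $\lambda$ of a product $X\times S^2$ does not depend on the metric of $S^2$. We do not treat the torus. Orbisurfaces, including those with finite first homology, are covered by the following consequence.

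\begin{coralph}\label{cor:orbi}
Let $O$ be a closed, connected two-dimensional orbifold of negative Euler characteristic, orientable or not, and let $h_1,h_2$ be smooth Riemannian metrics on $O$. Suppose that the Laplacians of $h_1$ and $h_2$ twisted by $\rho$ have the same lowest eigenvalue for every finite-dimensional unitary representation $\rho$ of $\pi_1(O)$. Then $h_1$ and $h_2$ are isometric. It is enough to assume this for the representations induced from the characters of one suitable subgroup of finite index.
\end{coralph}

\begin{proof}
Choose a finite normal covering $X\to O$ by a closed orientable surface, with deck group $G$. The genus of $X$ is at least two. The Laplacian of $X$ twisted by $\chi$ is unitarily equivalent to the Laplacian of $O$ twisted by the induced representation. Theorem~\ref{thm:main} with $\Phi=\Id$ gives an isometry $F\colon(X,h_1)\to(X,h_2)$ with $F_*=\pm\Id$. For $\gamma\in G$, the map $F\gamma F^{-1}\gamma^{-1}$ is an isometry of $h_2$ which acts trivially on $H_1(X,\Z)$. It is therefore a holomorphic automorphism, and it is the identity since the genus is at least two. So $F$ commutes with $G$ and descends to $O$.
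\end{proof}

\paragraph{Relation to previous results.}
The untwisted spectrum does not determine a surface, even in constant curvature, as Vign\'eras \cite{Vi} and Sunada \cite{Su} showed. For general metrics, Osgood, Phillips and Sarnak \cite{OPS} proved that isospectral sets are compact. In negative curvature, Guillemin and Kazhdan \cite{GK} excluded isospectral deformations. The closest global rigidity statements use the length spectrum marked by the fundamental group. They are due to Otal \cite{Ot} and Croke \cite{Cr} in negative curvature, and to Guillarmou, Lefeuvre and Paternain \cite{GLP} for Anosov metrics. Theorem~\ref{thm:main} uses a marking by homology only and needs no dynamical hypothesis. On the other hand, it says nothing about Ruelle zeta functions in variable curvature, whose zeros are not given by the Laplacian.

The Hessian of $\lambda_X$ appears in the work of Phillips--Sarnak \cite{PS} and Katsuda--Sunada \cite{KS} on closed geodesics in homology classes. With the theorem of Torelli, it gives Theorem~\ref{thm:main} for two hyperbolic metrics when $\Phi$ preserves the intersection form. Cornelissen and Peyerimhoff \cite{CP} use twisted spectra to distinguish finite covers of a common base. For periodic potentials on flat space, the analogous problem is that of Floquet isospectrality; see Eskin--Ralston--Trubowitz \cite{ERT} and the survey \cite{Ku}. The form of Theorem~\ref{thm:main} parallels the characterization of global fields by their Dirichlet $L$-series \cite{CdSLMS}. We are not aware of an earlier result which recovers an arbitrary metric from its twisted spectra.

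Laplacians with non-unitary twists were studied by M\"uller \cite{Mu}, and on surfaces in \cite{FS,BFS,NS}. Analytic dependence on the twist is also the main tool in the work of Humbert and Tao \cite{HT} on the Ruelle zeta function at zero. Although hypothesis (\ref{i1}) only involves self-adjoint operators, our proof takes place far from the unitary characters.

Three of the ideas below are borrowed. The use of large complex characters goes back to Thomas \cite{Th}. That Fourier coefficients can be read off near the crossings of a free dispersion relation is familiar from the theory of Fermi curves \cite{FKT}. Stationary phase at the zeros of a holomorphic one-form is the method of Bukhgeim \cite{Bu} and Guillarmou--Tzou \cite{GT} for the Calder\'on problem.

\paragraph{Outline of the proof.}
Write a character as $\exp\int(a+b)$, with $a$ a holomorphic and $b$ an antiholomorphic one-form. The eigenvalue $\lambda_X$ vanishes identically on the subspaces $\{b=0\}$ and $\{a=0\}$. We first show that this property singles out these two subspaces. This recovers the Hodge decomposition, and then the conformal structure.

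It remains to find the area form $\mu$. We expand $\lambda_X$ in powers of $b$. The coefficient of order two extends meromorphically to all holomorphic forms $a$. Its polar set contains the non-zero points of the lattice dual to the Jacobian. At such a point $\ell$, under a non-degeneracy condition, the residue is a known multiple of $|\widehat\mu(\ell)|^2$. Here $\widehat\mu$ is the Fourier transform of the image of $\mu$ in the Jacobian. Letting $\ell$ tend to infinity in the direction of a form $\omega$, we recover the products $\mu(p)\mu(q)$ over pairs of zeros of $\omega$, symmetrized if $X$ is hyperelliptic. This determines $\mu$ when $g\geq3$.

In genus two the zeros of $\omega$ are always exchanged by the hyperelliptic involution, so the odd part of $\mu$ is only found up to a sign at each point. If these signs did not agree, the polar set would split into two analytic curves. We show that both would be algebraic, which is absurd.

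\paragraph{Organization of the paper.}
Section~\ref{sec:prel} sets up the twisted operators and the stationary phase formula. The conformal structure is determined in Section~\ref{sec:conformal}. In Section~\ref{sec:area} we compute the residues and treat genus at least three. Section~\ref{sec:two} deals with genus two and completes the proof of Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prel}

We express the twisted Laplacian through $\partial$ and $\db$ (Section~\ref{subsec:lap}), describe the kernels of its factors (Section~\ref{subsec:lattice}), and record the oscillatory integrals used later (Section~\ref{subsec:phase}). Throughout, $X$ is oriented and carries the complex structure of its metric. If $X$ is hyperelliptic, $\sigma$ denotes the hyperelliptic involution. Integrals without a domain are over $X$.

\subsection{The twisted Laplacian}\label{subsec:lap}

Let $\cH$ be the space of holomorphic one-forms, so that $H^1(X,\C)=\cH\oplus\overline\cH$. To $\theta=a+b$ with $a\in\cH$ and $b\in\overline\cH$ we attach the character $\chi_\theta(\gamma)=\exp\int_\gamma\theta$. It is unitary if $\theta\in iH^1(X,\R)$. The substitution $U=u\exp\int^x\theta$ turns $\Delta^\sharp_{\chi_\theta}$ into an operator on functions $u$ on $X$. Since $d{*}d=2i\partial\db$, it is given by
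$$(\Delta^\sharp_{\chi_\theta}u)\,\dvol=-2i\,P_{a,b}u,\qquad P_{a,b}=(\partial+a)(\db+b),$$
where one-forms act by exterior multiplication. The operator $P_{a,b}$ maps functions to two-forms and depends only on the complex structure. For functions $u,v$ and a $(1,0)$-form $\eta$, Stokes' formula gives
\begin{equation}\label{eq:stokes}
\int\eta\wedge\db u=\int u\,\db\eta,\qquad \int v\,P_{a,b}u=\int u\,P_{-a,-b}v.
\end{equation}

The simple eigenvalue $0$ of the Laplacian continues to a simple eigenvalue $\lambda(\theta)$ of $\Delta^\sharp_{\chi_\theta}$, holomorphic for $\theta$ near $0$, and it is the only eigenvalue near $0$ \cite[Chapter VII]{Ka}. For small $\theta\in iH^1(X,\R)$ it equals $\lambda_X(\chi_\theta)$. Thus the germ of $\lambda_X$ determines the holomorphic germ $\lambda$. Put
$$\mu=\frac{\dvol}{\Vol(X)},\qquad \kappa(\theta)=\frac i2\Vol(X)\lambda(\theta).$$
The eigenvalue equation then reads
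\begin{equation}\label{eq:eigen}
P_{a,b}u=\kappa(a+b)\,u\,\mu.
\end{equation}
By \eqref{eq:stokes} we have $\lambda(-\theta)=\lambda(\theta)$. Since $P_{a,b}1=a\wedge b$, the germ $\lambda$ vanishes on $\cH$ and on $\overline\cH$.

\subsection{The operators $\partial+a$ and the lattice $\Lambda$}\label{subsec:lattice}

Fix a base point $x_0$, which we take to be a fixed point of $\sigma$ in the hyperelliptic case. For $a\in\cH$ define a function of modulus one on the universal cover by
$$e_a(x)=\exp\int_{x_0}^x(a-\bar a).$$
It transforms by a unitary character, and every unitary character arises in this way. The forms $a$ for which this character is trivial form a lattice $\Lambda$ of full rank in $\cH$. The functions $e_\ell$, $\ell\in\Lambda$, are the characters of the Jacobian of $X$ composed with the Abel--Jacobi map. We have
\begin{equation}\label{eq:gauge}
\partial+a=\bar e_a\,\partial\, e_a,\qquad \db+\bar a=e_a\,\db\,\bar e_a.
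\end{equation}
In the hyperelliptic case $\sigma^*a=-a$ for all $a\in\cH$, so $e_\ell\circ\sigma=\bar e_\ell$.

Let $W_a$ be the kernel of $\partial+a$ on $(0,1)$-forms. Then $W_0=\overline\cH$, and $W_{a+\ell}=\bar e_\ell W_a$ for $\ell\in\Lambda$. By ellipticity, if $a_n\to a$ and $w_n\in W_{a_n}$ have unit $L^2$-norm, a subsequence converges in $C^\infty$ to an element of $W_a$.

\begin{lem}\label{lem:W}
For $a\notin\Lambda$ the operator $\partial+a$ is injective on functions, and $\dim W_a=g-1$. The spaces $W_a$ form a holomorphic vector bundle over $\cH\setminus\Lambda$. If $a\neq0$, then
$$W_{sa}\longrightarrow\Big\{w\in\overline\cH:\int a\wedge w=0\Big\}\qquad\text{as }s\to0^+.$$
\end{lem}

\begin{proof}
By \eqref{eq:gauge}, multiplication by $e_a$ followed by complex conjugation identifies the two kernels with $H^0(X,L)$ and $H^0(X,K\otimes L)$. Here $K$ is the canonical bundle and $L$ is a flat unitary line bundle, non-trivial for $a\notin\Lambda$. The dimensions are $0$ and $g-1$, by the maximum principle and the Riemann--Roch theorem. A holomorphic Fredholm family with kernels of constant dimension has a holomorphic kernel bundle. Finally, integrating $(\partial+sa)w=0$ gives $\int a\wedge w=0$. So every limit of unit vectors in $W_{sa}$ lies in the stated space, which also has dimension $g-1$.
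\end{proof}

\subsection{Stationary phase}\label{subsec:phase}

The canonical system has no base points, so the forms $\omega\in\cH$ with simple zeros are open and dense. Let $\omega$ be such a form and $Z=Z(\omega)$ its set of $2g-2$ zeros. Near $p\in Z$ there is a coordinate $z=x+iy$ with $\omega=z\,dz$, unique up to sign. For a two-form $f=F\,dx\wedge dy$ we put $f(p)=F(0)$. For $\xi\in\cH$ we denote by $\xi(p)$ the value of $\xi/dz$ at $0$. Then
$$(\xi\wedge\bar\xi')(p)=-2i\,\xi(p)\overline{\xi'(p)},\qquad \Res_p\frac{\xi\xi'}{\omega}=\xi(p)\xi'(p).$$
A holomorphic one-form which vanishes on $Z$ is a multiple of $\omega$.

Suppose that $a_n\in\Lambda$ and $k_n\to+\infty$ satisfy $a_n/k_n\to\omega$. Each $p\in Z$ is the limit of a zero $p_n$ of $a_n$. In the coordinate at $p_n$ attached to $a_n/k_n$ we have $e_{a_n}=e_{a_n}(p_n)e^{2ik_nxy}$. Let $(f_n)$ be a sequence of two-forms bounded in $C^\infty$, with densities $F_{n,p}$ in these coordinates. The stationary phase formula \cite[Section 7.7]{Ho} gives
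\begin{equation}\label{eq:phase}
\int e_{a_n}^{\pm1}f_n=\frac\pi{k_n}\sum_{p\in Z}e_{a_n}(p_n)^{\pm1}\Big(F_{n,p}\mp\frac{\Box F_{n,p}}{2k_n}\Big)(0)+O(k_n^{-3}),
\end{equation}
where $\Box=\partial_z^2-\partial_{\bar z}^2=-i\partial_x\partial_y$.

\begin{lem}\label{lem:recurrence}
Let $\alpha,\beta\in\cH$ be such that $\omega=\alpha+\beta$ has simple zeros. There are $k_n\to+\infty$ and $\alpha_n,\beta_n\in\Lambda$ with $\alpha_n-k_n\alpha\to0$ and $\beta_n-k_n\beta\to0$, such that $a_n=\alpha_n+\beta_n$ satisfies
$$k_n\int e_{a_n}^{\pm1}f_n\longrightarrow\pi\sum_{p\in Z}f(p)\qquad\text{whenever }f_n\to f\text{ in }C^\infty.$$
\end{lem}

\begin{proof}
Let $c$ run through a basis of $H_1(X,\Z)$ and through one path from $x_0$ to each $p\in Z$. By Dirichlet's approximation theorem there are $k_n\to+\infty$ such that all the numbers $2k_n\IM\int_c\alpha$ and $2k_n\IM\int_c\beta$ tend to $0$ modulo $2\pi$. The closed paths provide $\alpha_n$ and $\beta_n$, and the other paths give $e_{a_n}(p)\to1$. Since $a_n-k_n\omega\to0$, the distance from $p_n$ to $p$ is $o(k_n^{-1})$. Hence $e_{a_n}(p_n)\to1$, and \eqref{eq:phase} applies.
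\end{proof}

\section{The conformal structure}\label{sec:conformal}

In Section~\ref{subsec:expansion} we expand the eigenvalue along $\cH$. In Section~\ref{subsec:planes} we characterize the Hodge decomposition in terms of $\lambda$. In Section~\ref{subsec:torelli} we reduce Theorem~\ref{thm:main} to the case of two conformal metrics.

\subsection{Expansion along the holomorphic forms}\label{subsec:expansion}

Write $P_a=P_{a,0}=(\partial+a)\db$. This operator kills the constants and, by \eqref{eq:stokes}, takes values in the two-forms of integral zero. We regard it as a map from the Sobolev space $H^2$ modulo constants to the $L^2$ two-forms of integral zero. In particular, $\ker P_a$ is always understood modulo constants.

The operator $P_0$ is invertible and $P_a-P_0$ is compact. So $P_a$ is Fredholm of index zero, and the set
$$\cD=\{a\in\cH:\ker P_a\neq0\}$$
is locally the zero set of a holomorphic function. It does not contain $0$, and $\cD=-\cD$ by \eqref{eq:stokes}. The inverse $G_a=P_a^{-1}$ is holomorphic on the connected set $\cH\setminus\cD$. For two-forms $f,f'$ of integral zero put
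$$B_a(f,f')=\int f\,G_af'.$$
Then $B_a(f,f')=B_{-a}(f',f)$. All these objects depend only on the complex structure. The metric enters through
$$Q_\mu(a,b)=B_a(f,f),\qquad\text{where }f=a\wedge b-\Big(\int a\wedge b\Big)\mu .$$

\begin{prop}\label{prop:expansion}
For small $a\in\cH$ and any $b\in\overline\cH$,
$$\kappa(a+\varepsilon b)=\varepsilon\int a\wedge b-\varepsilon^2Q_\mu(a,b)+O(\varepsilon^3).$$
\end{prop}

\begin{proof}
Insert $u=1+\varepsilon u_1+\varepsilon^2u_2+\dots$ and $\kappa=\varepsilon\kappa_1+\varepsilon^2\kappa_2+\dots$ into \eqref{eq:eigen}. We get
$$P_au_1+a\wedge b=\kappa_1\mu,\qquad P_au_2+(\partial+a)(u_1b)=\kappa_2\mu+\kappa_1u_1\mu.$$
Integrating the first equation gives $\kappa_1=\int a\wedge b$, and then $u_1=-G_af$. Integrating the second gives $\kappa_2=\int u_1(a\wedge b-\kappa_1\mu)=-B_a(f,f)$.
\end{proof}

As $\kappa$ vanishes on $\cH$ and on $\overline\cH$, its quadratic part is $\int a\wedge b$. For a real harmonic form $\xi$ this gives the classical formula
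\begin{equation}\label{eq:hessian}
\lambda(i\xi)=\frac1{\Vol(X)}\int\xi\wedge*\xi+O(|\xi|^3).
\end{equation}

\subsection{Linear subspaces on which the eigenvalue vanishes}\label{subsec:planes}

\begin{prop}\label{prop:planes}
Let $L$ be a complex subspace of $H^1(X,\C)$ with $L\oplus\overline L=H^1(X,\C)$. If the germ $\lambda$ vanishes on $L$, then $L=\cH$ or $L=\overline\cH$.
\end{prop}

\begin{proof}
The set of $a+b\in L$ for which $P_{a,b}$ is not injective is analytic and contains a neighborhood of $0$ in $L$. So it is all of $L$.

Suppose that $L$ is neither $\cH$ nor $\overline\cH$. Then $L$ contains an element $\theta_0=a_0+b_0$ with $a_0\neq0$ and $b_0\neq0$. Choose $\omega\in\cH$ with simple zeros such that
\begin{equation}\label{eq:choice}
\int a_0\wedge\bar\omega\neq0,\qquad\int b_0\wedge\omega\neq0 .
\end{equation}
Taking real parts maps $L$ bijectively onto $H^1(X,\R)$. So there is $\theta=\alpha+\bar\beta\in L$, with $\alpha,\beta\in\cH$ and $\alpha+\beta=\omega$. Let $k_n,\alpha_n,\beta_n,a_n$ be given by Lemma~\ref{lem:recurrence}.

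Fix $s>0$ so small that $sa_0$ and $s\bar b_0$ are not in $\Lambda$. We can write
$$k_n\theta+s\theta_0=(\alpha_n+\delta_n)+(\bar\beta_n+\epsilon_n),\qquad\delta_n\to sa_0,\quad\epsilon_n\to sb_0 .$$
By \eqref{eq:gauge}, the operator attached to this point of $L$ is
$$\bar e_{\alpha_n}(\partial+\delta_n)\,e_{a_n}(\db+\epsilon_n)\,\bar e_{\beta_n}.$$
It has a kernel, and $\db+\epsilon_n$ is injective for large $n$ by Lemma~\ref{lem:W}. Hence there are functions $u_n$ and forms $w_n\in W_{\delta_n}$ of unit norm with $(\db+\epsilon_n)u_n=\bar e_{a_n}w_n$.

The complex conjugate of $W_{-\bar\epsilon_n}$ consists of the $(1,0)$-forms $\xi_n$ with $\db\xi_n=\epsilon_n\wedge\xi_n$. For these, \eqref{eq:stokes} gives $\int\bar e_{a_n}\xi_n\wedge w_n=0$. Multiply by $k_n$ and pass to the limit along a subsequence. We obtain $w\in W_{sa_0}$ of unit norm such that
$$\sum_{p\in Z}(\xi\wedge w)(p)=0\qquad\text{for all }\xi\in\overline{W_{-s\bar b_0}} .$$

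Now let $s\to0$ and use Lemma~\ref{lem:W}. We find a non-zero $\xi_0\in\cH$ with $\int a_0\wedge\bar\xi_0=0$ such that $\sum_p\xi(p)\overline{\xi_0(p)}=0$ for all $\xi\in\cH$ with $\int b_0\wedge\xi=0$. The sum also vanishes for $\xi=\omega$, so by \eqref{eq:choice} it vanishes for all $\xi\in\cH$. Taking $\xi=\xi_0$ shows that $\xi_0$ is a multiple of $\omega$. This contradicts the first condition in \eqref{eq:choice}.
\end{proof}

\subsection{Reduction to conformal metrics}\label{subsec:torelli}

We use the theorem of Torelli in the following form \cite[Theorem 12.1]{Mi}. If $X_1,X_2$ are compact Riemann surfaces of genus at least two, then every isomorphism of their principally polarized Jacobians is, up to sign, induced by a biholomorphism $X_1\to X_2$.

\begin{prop}\label{prop:conformal}
Assume (\ref{i1}) of Theorem~\ref{thm:main}. Then $\Vol(X_1)=\Vol(X_2)$, and there is a conformal diffeomorphism $F\colon X_1\to X_2$ with $F_*=\pm\Phi$.
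\end{prop}

\begin{proof}
The holomorphic germs satisfy $\lambda_1\circ\Phi^*=\lambda_2$. So $\lambda_1$ vanishes on $L=\Phi^*\cH(X_2)$, and Proposition~\ref{prop:planes} applies because $\Phi^*$ is real. After reversing the orientation of $X_1$ if necessary, $\Phi^*$ respects the Hodge decompositions.

By \eqref{eq:hessian}, $\Phi^*$ multiplies the Hodge inner product by $\Vol(X_1)/\Vol(X_2)$. The Hodge inner product has determinant one in a basis of integral classes, so this ratio is one. Thus $\Phi^*$ preserves both the inner product and the Hodge star, and hence the cup product. So $\Phi$ is an isomorphism of principally polarized Jacobians.
\end{proof}

We pull back the metric of $X_2$ by $F$ and use that $\lambda$ is even. In the rest of the paper we therefore consider one Riemann surface $X$ with two conformal metrics which have the same area and the same germ $\lambda$. Let $\mu_1,\mu_2$ be their normalized area forms. By Proposition~\ref{prop:expansion} and analytic continuation,
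\begin{equation}\label{eq:Q}
Q_{\mu_1}(a,b)=Q_{\mu_2}(a,b)\qquad\text{for all }a\in\cH\setminus\cD,\ b\in\overline\cH .
\end{equation}

\section{The area form}\label{sec:area}

We compute the residues of $Q_\mu$ at the lattice points in Section~\ref{subsec:residue}. Section~\ref{subsec:generic} describes the values of the functions $e_\ell$ on a generic canonical divisor. In Section~\ref{subsec:genus3} we combine the two and determine $\mu$ when $g\geq3$.

\subsection{The poles at the lattice points}\label{subsec:residue}

For $\ell\in\Lambda$ put $\widehat\mu(\ell)=\int e_\ell\,\mu$. From \eqref{eq:gauge} and $\db\bar e_\ell=\bar\ell\,\bar e_\ell$ we get
\begin{equation}\label{eq:kernel}
P_\ell\,\bar e_\ell=0,\qquad P_{-\ell}\,e_\ell=0 .
\end{equation}
In particular $\Lambda\setminus\{0\}\subset\cD$. We call $\ell\in\Lambda\setminus\{0\}$ \emph{regular} if $\ker P_\ell$ is spanned by $\bar e_\ell$.

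\begin{prop}\label{prop:residue}
If $\ell$ is regular, then $(1+t)\ell\notin\cD$ for small $t\neq0$, and
$$\lim_{t\to0}t\,Q_\mu\big((1+t)\ell,\bar\ell\,\big)=|\widehat\mu(\ell)|^2\int\ell\wedge\bar\ell .$$
Consequently $|\widehat\mu_1(\ell)|=|\widehat\mu_2(\ell)|$.
\end{prop}

\begin{proof}
The range of $P_\ell$ has codimension one. By \eqref{eq:stokes} and \eqref{eq:kernel}, it is the annihilator of $e_\ell$. We have $P_{(1+t)\ell}=P_\ell+t\,\ell\wedge\db$, and the perturbation pairs the kernel with the cokernel by
$$\int e_\ell\,\ell\wedge\db\bar e_\ell=\int\ell\wedge\bar\ell=:m\neq0 .$$
Hence $P_{(1+t)\ell}$ is invertible for small $t\neq0$, and
$$G_{(1+t)\ell}f=\frac{1}{tm}\Big(\int e_\ell f\Big)\bar e_\ell+O(1).$$
The form $f$ in the definition of $Q_\mu$ is $(1+t)(\ell\wedge\bar\ell-m\mu)$. Since $e_\ell^{\pm1}\ell=\pm\partial e_\ell^{\pm1}$, we have $\int e_\ell^{\pm1}\ell\wedge\bar\ell=0$. The limit is therefore $m^{-1}\cdot m\widehat\mu(\ell)\cdot m\overline{\widehat\mu(\ell)}$. The last assertion follows from \eqref{eq:Q}.
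\end{proof}

We do not know which lattice points are regular, but the following test will produce enough of them.

\begin{lem}\label{lem:regular}
Let $\ell\in\Lambda\setminus\{0\}$. If the sesquilinear form
$$T_\ell(\xi,\xi')=\int\bar e_\ell\,\xi\wedge\bar\xi'$$
is non-degenerate on some hyperplane of $\cH$, then $\ell$ is regular.
\end{lem}

\begin{proof}
If $P_\ell u=0$, then $\db u\in W_\ell$, so $\db u=\bar e_\ell\bar\xi'$ with $\xi'\in\cH$. By \eqref{eq:stokes}, $T_\ell(\xi,\xi')=0$ for all $\xi\in\cH$. As $T_\ell$ has rank at least $g-1$, we get $\dim\ker P_\ell\leq1$.
\end{proof}

\subsection{Generic canonical divisors}\label{subsec:generic}

For $\omega\in\cH$ with simple zeros, let $\T_\omega\subset(S^1)^Z$ be the closure of the group
$$\big\{(c\,e_\ell(p))_{p\in Z}:c\in S^1,\ \ell\in\Lambda\big\}.$$
If $X$ is hyperelliptic, then $Z$ consists of $g-1$ pairs $\{p,\sigma p\}$ with $p\neq\sigma p$.

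\begin{lem}\label{lem:generic}
For a dense set of forms $\omega\in\cH$, which we call generic, the zeros are simple and
$$\T_\omega=\begin{cases}(S^1)^Z&\text{if $X$ is not hyperelliptic,}\\ \{t:t_p\,t_{\sigma p}\text{ does not depend on }p\}&\text{if $X$ is hyperelliptic.}\end{cases}$$
In both cases $\T_\omega$ is connected.
\end{lem}

\begin{proof}
A character $t\mapsto\prod t_p^{n_p}$ is trivial on $\T_\omega$ exactly when the divisor $\sum n_p\,p$ has degree zero and trivial image in the Jacobian. We determine these vectors $n\in\Z^Z$.

On a small ball of forms with simple zeros, the zeros are holomorphic functions of $\omega$. For fixed $n$ with $\sum n_p=0$, the image of $\sum n_p\,p$ in the Jacobian either vanishes on the whole ball or vanishes only on a closed nowhere dense set. We remove these countably many nowhere dense sets. For the remaining $\omega$, every relation $n$ holds on the whole ball and can be differentiated. When $\omega$ moves in the direction $\xi'$, the zero $p$ moves with velocity $-\xi'(p)$ in the coordinate $z$. Thus
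\begin{equation}\label{eq:relation}
\sum_{p\in Z}n_p\Res_p\frac{\xi\xi'}\omega=0\qquad\text{for all }\xi,\xi'\in\cH .
\end{equation}

If $X$ is not hyperelliptic, the products $\xi\xi'$ span $H^0(X,K^2)$, by the theorem of Max Noether \cite[Chapter III, \S2]{ACGH}. The map $q\mapsto(\Res_p q/\omega)_{p\in Z}$ on this space has kernel $\omega\cH$, so its image has dimension $2g-3$. By the residue theorem, the image is the hyperplane of vectors with sum zero. So \eqref{eq:relation} forces $n$ to be constant, and hence zero.

If $X$ is hyperelliptic, fix $p\in Z$ and choose $\xi\in\cH$ which vanishes on $Z\setminus\{p,\sigma p\}$ but not at $p$. The form $\xi^2/\omega$ has exactly two poles, with opposite non-zero residues. So \eqref{eq:relation} gives $n_p=n_{\sigma p}$. Conversely, every $\sigma$-invariant $n$ of sum zero is a relation, because $e_\ell(p)e_\ell(\sigma p)=1$. The description of $\T_\omega$ follows by duality.
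\end{proof}

\subsection{Surfaces of genus at least three}\label{subsec:genus3}

The next proposition holds for all $g\geq2$.

\begin{prop}\label{prop:moduli}
If $\omega$ is generic, then
\begin{equation}\label{eq:moduli}
\Big|\sum_{p\in Z}t_p\,\mu_1(p)\Big|^2=\Big|\sum_{p\in Z}t_p\,\mu_2(p)\Big|^2\qquad\text{for all }t\in\T_\omega .
\end{equation}
\end{prop}

\begin{proof}
Fix a complement $V$ of $\C\omega$ in $\cH$ and a basis of $V$. Let $D(t)$ be the determinant of the form $\sum_p\bar t_p\,\xi(p)\overline{\xi'(p)}$ on $V$. For $t=(1,\dots,1)$ this form is positive definite, so $D$ is not identically zero on $\T_\omega$.

Take $k_n$ and $a_n$ from Lemma~\ref{lem:recurrence}, with $\alpha=\omega$ and $\beta=0$. Let $\ell\in\Lambda$ and $t_p=e_\ell(p)$. Since $e_{a_n+\ell}=e_{a_n}e_\ell$, that lemma gives
$$k_n\widehat\mu_j(a_n+\ell)\to\pi\sum_pt_p\,\mu_j(p),\qquad k_nT_{a_n+\ell}(\xi,\xi')\to-2\pi i\sum_p\bar t_p\,\xi(p)\overline{\xi'(p)} .$$
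If $D(t)\neq0$, then $a_n+\ell$ is regular for large $n$ by Lemma~\ref{lem:regular}. Proposition~\ref{prop:residue} then gives \eqref{eq:moduli} for this $t$ and for its multiples by $S^1$.

By density, the product of $D$ with the difference of the two sides of \eqref{eq:moduli} vanishes on $\T_\omega$. Both factors are real analytic on a connected torus, and the first is not identically zero. So the second vanishes.
\end{proof}

In the hyperelliptic case we decompose $\mu_j=\mu_j^++\mu_j^-$, where $\sigma^*\mu_j^\pm=\pm\mu_j^\pm$. Write $Z=\{p_i,\sigma p_i:1\leq i\leq g-1\}$. The coordinates at $p_i$ and $\sigma p_i$ correspond under $\sigma$ up to a factor $\pm\sqrt{-1}$, so $f(\sigma p_i)=(\sigma^*f)(p_i)$ for every two-form $f$. Taking $t_{p_i}=\bar t_{\sigma p_i}$ of argument $\varphi_i$ in \eqref{eq:moduli}, we find that
\begin{equation}\label{eq:hyper}
\Big(\sum_i\mu_j^+(p_i)\cos\varphi_i\Big)^2+\Big(\sum_i\mu_j^-(p_i)\sin\varphi_i\Big)^2
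\end{equation}
is the same for $j=1$ and $j=2$, for all real $\varphi_1,\dots,\varphi_{g-1}$.

\begin{thm}\label{thm:genus3}
Let $g\geq3$. Then $\mu_1=\mu_2$, or $X$ is hyperelliptic and $\mu_1=\sigma^*\mu_2$.
\end{thm}

\begin{proof}
Any two distinct points of $X$ are zeros of a non-zero holomorphic one-form, and all nearby forms have zeros near these points. So the pairs $(p,q)$ of distinct zeros of generic forms are dense in $X\times X$. In the hyperelliptic case this remains true if we require $q\neq\sigma p$.

If $X$ is not hyperelliptic, the coefficient of $t_p\bar t_q$ in \eqref{eq:moduli} gives $\mu_1(p)\mu_1(q)=\mu_2(p)\mu_2(q)$ for these pairs. This identity does not depend on the coordinates. By continuity $\mu_1\otimes\mu_1=\mu_2\otimes\mu_2$ on $X\times X$, and positivity gives $\mu_1=\mu_2$.

If $X$ is hyperelliptic, compare the coefficients of $\cos\varphi_1\cos\varphi_2$ and of $\sin\varphi_1\sin\varphi_2$ in \eqref{eq:hyper}. In the same way we get $\mu_1^\pm\otimes\mu_1^\pm=\mu_2^\pm\otimes\mu_2^\pm$ on $X\times X$. Hence $\mu_1^+=\mu_2^+$, and $\mu_1^-=\pm\mu_2^-$ with one sign for the whole surface.
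\end{proof}

\section{Surfaces of genus two}\label{sec:two}

Now let $g=2$. Then $X$ is hyperelliptic, $\cH\simeq\C^2$, and $\cD$ is an analytic curve. The zeros of generic forms are dense in $X$, so \eqref{eq:hyper} with $\varphi_1=0$ gives $\mu_1^+=\mu_2^+$. We must show that one of the odd forms
$$\nu_1=\mu_1^--\mu_2^-,\qquad\nu_2=\mu_1^-+\mu_2^-$$
vanishes identically. In Section~\ref{subsec:split} we use them to split $\cD$ into two curves. Section~\ref{subsec:algebraic} gives a criterion for these curves to be algebraic, and we conclude in Section~\ref{subsec:end}.

\subsection{A splitting of the polar set}\label{subsec:split}

For $a\in\cD\setminus\Lambda$, the map $u\mapsto\db u$ embeds $\ker P_a$ into the line $W_a$. So $\ker P_a$ is one-dimensional. Let $\nu$ be a two-form of integral zero. We say that a curve $C\subset\cD$ is \emph{orthogonal to $\nu$} if $\int u\nu=0$ for all $a\in C\setminus\Lambda$ and all $u\in\ker P_a$.

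\begin{lem}\label{lem:split}
Every irreducible component of $\cD$ is orthogonal to $\nu_1$ or to $\nu_2$.
\end{lem}

\begin{proof}
We have $\sigma^*P_a=P_{-a}\sigma^*$, and therefore
$$B_a(\sigma^*f,\sigma^*f')=B_{-a}(f,f')=B_a(f',f).$$
Thus $B_a$ is symmetric on odd forms, and $B_a(f,f')+B_a(f',f)=0$ if $f$ is even and $f'$ is odd. The forms $a\wedge b$ are even, so
$$Q_{\mu_j}(a,b)=Q_{\mu_j^+}(a,b)+\Big(\int a\wedge b\Big)^2B_a(\mu_j^-,\mu_j^-).$$
From \eqref{eq:Q} and $\mu_1^+=\mu_2^+$ we conclude that $B_a(\nu_1,\nu_2)=0$ for all $a\notin\cD$.

Near a point of $\cD\setminus\Lambda$, take the Schur complement of $P_a$ with respect to the one-dimensional kernel and cokernel at that point. This gives a holomorphic function $\tau$ with zero set $\cD$, and holomorphic families of functions $u_a,v_a$, such that
$$G_af-\frac1{\tau(a)}\Big(\int v_af\Big)u_a$$
is holomorphic in $a$. For $a\in\cD$, the function $u_a$ spans $\ker P_a$ and $v_a$ spans $\ker P_{-a}$.

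Multiplying $B_a(\nu_1,\nu_2)=0$ by $\tau(a)$, we obtain $\int u_a\nu_1\cdot\int v_a\nu_2=0$ on $\cD$. There $\sigma^*v_a$ is a non-zero multiple of $u_a$, so $\int u_a\nu_1\cdot\int u_a\nu_2=0$. Hence $\cD\setminus\Lambda$ is the union of the two analytic subsets defined by $\int u_a\nu_1=0$ and by $\int u_a\nu_2=0$. An irreducible curve remains irreducible when a discrete set is removed, and the lemma follows.
\end{proof}

\subsection{Curves orthogonal to an odd form}\label{subsec:algebraic}

We need two facts on analytic curves. By a theorem of Rudin \cite{Ru}, a closed analytic curve in $\C^2$ contained in a region $|z_2|\leq c\,(1+|z_1|)$ is algebraic. By the theorem of Remmert--Stein \cite{Ch}, an analytic curve in the complement of a discrete subset of $\C^2$ has analytic closure.

\begin{prop}\label{prop:algebraic}
Let $\nu\neq0$ be a smooth two-form with $\sigma^*\nu=-\nu$. If a union $C$ of irreducible components of $\cD$ is orthogonal to $\nu$, then $C$ is algebraic.
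\end{prop}

\begin{proof}
Since $\int\nu=0$, there is a $(1,0)$-form $\eta$ with $\db\eta=\nu$, and we may assume $\sigma^*\eta=-\eta$. Each $e_\ell$ with $\ell\neq0$ is real analytic and non-constant. So we can choose $p\in X$ such that
\begin{equation}\label{eq:p}
p\neq\sigma p,\qquad\nu\text{ does not vanish at }p,\qquad e_\ell(p)^2\neq1\quad\text{for all }\ell\in\Lambda\setminus\{0\}.
\end{equation}
Let $\omega\in\cH$ have zeros $p$ and $\sigma p$, and let $\xi\in\cH$ be non-zero at $p$.

Suppose that $C$ is not algebraic. By Rudin's theorem, there are $d_n\in C$ with $|d_n|\to\infty$ and $\C d_n\to\C\omega$. Choose $a_n\in\Lambda$ at bounded distance from $d_n$, and put $k_n=|a_n|$. After passing to a subsequence and rescaling $\omega$, we may assume that
$$a_n/k_n\to\omega,\qquad d_n-a_n\to\delta_0,\qquad t_n:=e_{a_n}(p_n)\to t .$$

Let $z$ be the coordinate at $p$ attached to $\omega$. For $\delta\notin\Lambda$ and a generator $w$ of $W_\delta$, let $A$ and $A^\sigma$ be the densities of $\xi\wedge w$ and $\sigma^*(\xi\wedge w)$ in this coordinate. They do not both vanish at $0$. Otherwise $w/\bar\omega$ would be a non-zero function in the kernel of $\partial+\delta$, contrary to Lemma~\ref{lem:W}. Write $w\cdot\sigma^*w=q\,d\bar z^2$. Since $\sigma^*w\in W_{-\delta}$, the function $q$ is antiholomorphic.

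\begin{claim}
There is a constant $c$ with the following property. If $\delta_n\to\delta\notin\Lambda$ and $a_n+\delta_n\in C$ along a subsequence, then $\delta$ satisfies
\begin{equation}\label{eq:limit}
A(0)=-t^2A^\sigma(0),\qquad q_{\bar z}(0)=c\,q(0).
\end{equation}
\end{claim}

To prove the claim, let $u_n$ span $\ker P_{a_n+\delta_n}$. Then $\db u_n=\bar e_{a_n}w_n$ with $w_n\in W_{\delta_n}$, and we may assume that $w_n\to w\neq0$ in $C^\infty$. By \eqref{eq:stokes} and the orthogonality to $\nu$,
$$\int\bar e_{a_n}\,\xi\wedge w_n=0,\qquad\int\bar e_{a_n}(\eta-c_n\xi)\wedge w_n=0,$$
where $c_n=(\eta/\xi)(p_n)$. We apply \eqref{eq:phase}, moving the contribution of $\sigma p_n$ to $p_n$ by means of $\sigma$. If $F_n$ and $F_n^\sigma$ are the densities of $f_n$ and $\sigma^*f_n$ at $p_n$, this gives
$$\frac{k_n}\pi\int\bar e_{a_n}f_n=\bar t_n\Big(F_n+\frac{\Box F_n}{2k_n}\Big)(0)+t_n\Big(F_n^\sigma-\frac{\Box F_n^\sigma}{2k_n}\Big)(0)+O(k_n^{-2}).$$
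The first integral yields $\bar tA(0)+tA^\sigma(0)=0$. This is the first equation in \eqref{eq:limit}, and it implies that $A(0)$ and $A^\sigma(0)$ are both non-zero.

In the second integral $F_n(0)=F_n^\sigma(0)=0$, because $\eta/\xi$ is $\sigma$-invariant. Put $\phi=\eta/\xi-(\eta/\xi)(p)$. The next order gives
$$\bar t\,\Box(\phi A)(0)-t\,\Box(\phi A^\sigma)(0)=0 .$$
Divide by $2\bar tA(0)=-2tA^\sigma(0)$ and use $\phi(0)=0$. We obtain
$$\Box\phi+\phi_z\,\partial_z\log(AA^\sigma)-\phi_{\bar z}\,\partial_{\bar z}\log(AA^\sigma)=0\qquad\text{at }z=0 .$$
The product $AA^\sigma$ is a constant multiple of $(\xi/dz)^2q$. Hence $\partial_z\log(AA^\sigma)$ does not depend on $\delta$, and $\partial_{\bar z}\log(AA^\sigma)=q_{\bar z}/q$. Moreover $\phi_{\bar z}(0)\neq0$, because $\nu$ does not vanish at $p$. The claim follows.

\medbreak
Next we show that the set $S$ of solutions $\delta\notin\Lambda$ of \eqref{eq:limit} is countable. Let $E\subset\cH\setminus\Lambda$ be the analytic set defined by the second equation alone. Replacing $\delta$ by $\delta+\ell$ replaces $w$ by $\bar e_\ell w$. This leaves $q$ unchanged and multiplies $A(0)/A^\sigma(0)$ by $\bar e_\ell(p)^2$. In particular $E$ is $\Lambda$-invariant.

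The set $E$ is not all of $\cH\setminus\Lambda$. Indeed, take $p'\neq p,\sigma p$. The line bundle $\mathcal O(p+p')\otimes K^{-1}$ has degree zero and is non-trivial. So there is $\delta\notin\Lambda$ for which $w$ has the divisor $p+p'$. Then $q$ has a simple zero at $p$, and $\delta\notin E$.

Therefore the closure $\overline E$ is empty or a $\Lambda$-invariant analytic curve, and $\overline E/\Lambda$ is a compact curve in the torus $\cH/\Lambda$. The normalization of a component of $\overline E/\Lambda$ is a compact Riemann surface. Its fundamental group has non-trivial image in $\Lambda$, since a holomorphic map from a compact Riemann surface to $\cH$ is constant. Hence each irreducible component $E_0$ of $\overline E$ is invariant under some $\ell\in\Lambda\setminus\{0\}$.

If the analytic set $S$ were uncountable, it would contain $E_0\setminus\Lambda$ for one such component. The ratio $A(0)/A^\sigma(0)$ would equal $-t^2$ there. This forces $e_\ell(p)^2=1$, contrary to \eqref{eq:p}. So $S$ is countable.

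\medbreak
Finally, choose a ball in $\cH$ centered at $\delta_0$ whose boundary avoids the countable set $S\cup\Lambda$. By the claim and compactness, the curve $C-a_n$ does not meet this boundary for large $n$. But it contains the point $d_n-a_n$, which lies inside the ball. We have found a non-empty compact analytic curve in $\C^2$, which is impossible.
\end{proof}

\subsection{End of the proof}\label{subsec:end}

\begin{thm}\label{thm:genus2}
Let $g=2$. Then $\mu_1=\mu_2$ or $\mu_1=\sigma^*\mu_2$.
\end{thm}

\begin{proof}
Suppose that $\nu_1\neq0$ and $\nu_2\neq0$. By Lemma~\ref{lem:split} and Proposition~\ref{prop:algebraic}, $\cD$ is the union of two algebraic curves. But $\cD$ contains $\Lambda\setminus\{0\}$ by \eqref{eq:kernel}, and no non-zero polynomial vanishes on this set. So $\nu_1=0$ or $\nu_2=0$. Together with $\mu_1^+=\mu_2^+$, this proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
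Statement (\ref{i3}) implies (\ref{i2}) by \eqref{eq:stokes}, and (\ref{i2}) clearly implies (\ref{i1}). Assume (\ref{i1}), and let $F$ be the conformal map of Proposition~\ref{prop:conformal}. The two surfaces have the same area. By Theorems~\ref{thm:genus3} and~\ref{thm:genus2}, either $F$ preserves the area forms, or $X_1$ is hyperelliptic and $F\circ\sigma$ does. A conformal map which preserves area is an isometry. Since $\sigma_*=-\Id$, this isometry induces $\pm\Phi$.
\end{proof}

\end{document}
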